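\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts}
\usepackage{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^{d-1}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Lb}{\underline{L}}

\begin{document}
\title[A sharp scattering bound for the conformal wave equation]{A sharp scattering bound for the conformal nonlinear wave equation at the critical Sobolev regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that large solutions of the defocusing conformal wave equation obey the Strichartz inequality of the free equation. In every dimension $d \geq 3$, initial data in $\dot{H}^{1/2} \times \dot{H}^{-1/2}$ with one angular derivative in the same space give a global scattering solution, whose scattering norm is at most a constant times the norm of the data. No symmetry is assumed, and the linear bound is optimal. For radial data in the critical Sobolev space we also obtain polynomial bounds for all intercritical powers and for a range of subconformal powers.
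\end{abstract}
\maketitle

\section{Introduction}
We study real valued solutions of
\begin{equation}\label{1.1}
u_{tt} - \Delta u + |u|^{\frac{4}{d-1}} u = 0, \qquad u(0,x) = u_0, \qquad u_t(0,x) = u_1,
\end{equation}
on $\R \times \R^d$, $d \geq 3$. Write $\cH^{\sigma} = \dot{H}^{\sigma} \times \dot{H}^{\sigma - 1}$, $x = r\omega$ with $\omega \in \Sp$, and $\Omega = (1 - \Delta_{\omega})^{1/2}$. Thus
\[
\| \Omega f \|_{\dot{H}^{\sigma}}^2 = \| f \|_{\dot{H}^{\sigma}}^2 + \sum_{j < k} \| (x_j \partial_k - x_k \partial_j) f \|_{\dot{H}^{\sigma}}^2,
\]
and $\Omega f = f$ when $f$ is radial. Our main result is the following.

\begin{theorem}\label{t1}
Let $d \geq 3$ and suppose that
\begin{equation}\label{1.2}
A = \| (\Omega u_0, \Omega u_1) \|_{\cH^{1/2}} < \infty.
\end{equation}
Then the solution of \eqref{1.1} is global, scatters, and satisfies
\begin{equation}\label{1.3}
\| u \|_{L_{t,x}^{\frac{2(d+1)}{d-1}}(\R \times \R^d)} \leq C(d) A.
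\end{equation}
In addition, $\sup_t \| (u(t), u_t(t)) \|_{\cH^{1/2}} \lesssim_d A + A^{\frac{d+3}{d-1}}$.
\end{theorem}

For radial data $A$ is the critical Sobolev norm, and \eqref{1.3} has exactly the form of the inequality of \cite{Str77} for free waves.

Equation \eqref{1.1} belongs to the family
\begin{equation}\label{1.4}
u_{tt} - \Delta u + F(u) = 0, \qquad F(u) = |u|^{p-1} u, \qquad p > 1.
\end{equation}
The map $u \mapsto \lambda^{\frac{2}{p-1}} u(\lambda t, \lambda x)$ preserves both \eqref{1.4} and the $\cH^{s}$ norm of the data, where
\begin{equation}\label{1.5}
s = \frac{d}{2} - \frac{2}{p-1}.
\end{equation}
The conformal power corresponds to $s = \frac12$ and the energy-critical power to $s = 1$. Under radial symmetry our argument works on both sides of the conformal power.

\begin{theorem}\label{t2}
Let $d \geq 3$ and $\frac12 - \frac{1}{2p} < s < 1$. For radial data with $A = \| (u_0, u_1) \|_{\cH^s} < \infty$, the solution of \eqref{1.4} is global and scatters, and for some $c = c(d,p) \geq 1$,
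\begin{equation}\label{1.6}
\big\| |x|^{\frac{1-2s}{p+1}} u \big\|_{L_{t,x}^{p+1}} + \sup_t \| (u(t), u_t(t)) \|_{\cH^s} \lesssim_{d,p} A + A^{c}.
\end{equation}
If $\frac12 \leq s < 1$, then also
\begin{equation}\label{1.7}
\big\| |x|^{\frac{1-2s}{p+1}} u \big\|_{L_{t,x}^{p+1}} \lesssim_{d,p} A, \qquad \| u \|_{L_{t,x}^{\frac{(d+1)(p-1)}{2}}} \lesssim_{d,p} A + A^{c}.
\end{equation}
\end{theorem}

\begin{remark}
The linear bounds in \eqref{1.3} and \eqref{1.7} are optimal for every size of $A$. Take $u_1 = 0$ and $u_0 = \lambda \chi$, where $\chi \in C_0^{\infty}$ is radial and equals $1$ on $|x| \leq 2$. By finite propagation speed, $u = \lambda U(\lambda^{\frac{p-1}{2}} t)$ for $|x| \leq 1$ and $0 \leq t \leq 1$, where $U$ is the periodic solution of $U'' + F(U) = 0$, $U(0) = 1$, $U'(0) = 0$. This region alone contributes $\gtrsim \lambda \sim A$.
\end{remark}

Local well-posedness and small data scattering for \eqref{1.1} in $\cH^{1/2}$ go back to \cite{LS95}, where the exponent $\frac12$ is also shown to be sharp. Large data of finite conformal energy scatter by \cite{Str68}. The central conjecture for \eqref{1.1} is that every datum in $\cH^{1/2}$ scatters, although no conserved quantity is known to control this norm. The earlier results closest to ours concern radial data.

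\begin{proposition}\label{p1}
Let $(u_0,u_1)$ be radial.
\begin{enumerate}
\item If $d \geq 4$ and the data have norm $M$ in $B_{1,1}^{\frac{d+1}{2}} \times B_{1,1}^{\frac{d-1}{2}}$, then the left side of \eqref{1.3} is $\lesssim M + M^{\frac{d-1}{d-3}}$.
\item If $d \geq 3$, $\frac12 \leq s < 1$, and the data lie in $\cH^s$, then the solution of \eqref{1.4} scatters. Its scattering norm is bounded by some function of the $\cH^s$ norm of the data.
\end{enumerate}
\end{proposition}
\begin{proof}
The first part is the main theorem of \cite{Dod22}, which followed \cite{Dod16} and \cite{MYZ20}. The second is proved in \cite{Dod18a}, \cite{Dod18b} for $d = 3$ and in \cite{Dod23a}, \cite{Dod23b} for $d \geq 4$.
\end{proof}

The function in the second part comes from a profile decomposition and is not explicit. The polynomial bounds of \cite{Dod22}, and their intercritical versions in \cite{Dod23b}, require $d \geq 4$, radial symmetry, and a Besov space much smaller than $\cH^s$. Theorem \ref{t1} determines the size of the optimal function for \eqref{1.1}, includes the cubic equation on $\R^3$, and replaces symmetry by one angular derivative. The proof does not use Proposition \ref{p1}. We do not remove the angular derivative, so the conjecture for all of $\cH^{1/2}$ is not proved here.

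Angular regularity is a familiar substitute for symmetry in linear estimates and small data problems, see \cite{Ste05} and \cite{FW11}. For other large nonradial data see \cite{Yan19}, which treats weighted energy spaces, and \cite{Dod21}, which treats Besov data for $d = 3$ and $3 < p < 5$. For the latter powers, \cite{DLMM18} shows that a bounded critical norm implies scattering.

As an example, let $\varphi_j$ be any bounded family of Schwartz functions, radial or not, and take
\[
u_0 = \sum_{j \in \mathbb{Z}} c_j 2^{j \frac{d-1}{2}} \varphi_j(2^j x), \qquad u_1 = 0.
\]
Then \eqref{1.3} bounds the scattering norm by $C (\sum c_j^2)^{1/2}$, however many scales are present. The same bound holds if each term is first evolved by the free flow for an arbitrary time, so that the terms focus at different moments.\medskip

As in \cite{Dod22}, we subtract an explicit wave from $u$ and estimate a weighted energy of the remainder. In place of the conformal energy we apply the multiplier $r(\partial_t + \partial_r)$ to $r^{\frac{d-1}{2}} u$. This is one of the multipliers of \cite{DR10}, and the corresponding identity for \eqref{1.4} is in \cite{Yan19}. See also \cite{She18} for related estimates on inward and outward energies. The multiplier is invariant under scaling and time translation, and the spacetime integral that it controls is the one in \eqref{1.3}. Its initial energy, however, is in general infinite under \eqref{1.2}.

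The multiplier does not differentiate outgoing waves, so only a part of the incoming wave has to be subtracted. We take the incoming radiation field \cite{Fri62} of the free solution and keep, at radius $r$, the frequencies above $\Lambda \Omega^2 / r$. This is a position dependent form of the Fourier truncation of \cite{Bou98} and \cite{KPV00}. The truncation costs $\Lambda A^2$ in weighted energy. The subtracted wave oscillates only across the cones $t + r = \text{constant}$, so its interaction with the remainder is controlled by the flux of potential energy through these cones, with a gain of $\Lambda^{-1}$. The choice $\Lambda \sim A^{p-1}$ balances the two effects and gives \eqref{1.3}.

\begin{remark}
By a solution we mean a function $u$ with $(u,u_t) \in C_t \cH^s$ that satisfies the Duhamel formula and belongs, on compact time intervals, to the space $Y$ of Section 2. For \eqref{1.1}, $Y = L_{t,x}^{\frac{2(d+1)}{d-1}}$. In Theorem \ref{t2} solutions are understood to be radial. Scattering means that there are free waves $w^{\pm}$ with $\| (u - w^{\pm}, u_t - w_t^{\pm})(t) \|_{\cH^s} \to 0$ as $t \to \pm \infty$.
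\end{remark}

\section{Weighted Strichartz estimates and the local theory}
We treat two cases together:
\begin{itemize}
\item[(C)] $s = \frac12$, with no symmetry;
\item[(R)] $\frac12 - \frac{1}{2p} < s < 1$, and all functions are radial.
\end{itemize}
In case (R), $\Omega$ is the identity and all norms on the sphere are equivalent. Unless indicated otherwise, implicit constants depend only on $d$, $p$, and the exponents in the estimate. Put $q = \frac{2(d+1)}{d-1}$ and
\begin{equation}\label{2.1}
\kappa = \frac12 - s, \qquad \gamma = 2 - 2s = 1 + 2\kappa, \qquad \beta = \frac{(d-1)(p-1)}{2} = 2 - (p-1)\kappa.
\end{equation}
In case (C), $\kappa = 0$, $\gamma = 1$ and $\beta = 2$. In both cases
\begin{equation}\label{2.2}
\kappa < \frac{1}{2p}, \qquad 0 < \gamma < 2, \qquad \beta - \gamma = 1 - (p+1)\kappa > 0.
\end{equation}

We need three known linear estimates.

\begin{theorem}[Linear estimates]\label{t3}
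Let $d \geq 3$. If $u_{tt} - \Delta u = G$ with data $(u_0,u_1)$, then
\begin{equation}\label{2.3}
\| u \|_{L_{t,x}^q} + \| |\nabla|^{-1} u_t \|_{L_{t,x}^q} + \| (u,u_t) \|_{C_t \cH^{1/2}} \lesssim \| (u_0,u_1) \|_{\cH^{1/2}} + \| G \|_{L_{t,x}^{q'}}.
\end{equation}
Let $w$ be the free wave with data $(u_0,u_1)$. For $2 \leq a \leq \infty$ and $\frac12 - \frac1a < \sigma < 1$,
\begin{equation}\label{2.4}
\| r^{\frac d2 - \sigma} u_0 \|_{L^a(\frac{dr}{r}; L_{\omega}^2)} + \| r^{\frac d2 - \sigma} w \|_{L^a(\frac{dr dt}{r^2}; L_{\omega}^2)} \lesssim \| (u_0,u_1) \|_{\cH^{\sigma}}.
\end{equation}
Finally,
\begin{equation}\label{2.5}
\sup_{R > 0} \frac1R \int_{\R} \int_{|x| \leq R} |w|^2 dx dt \lesssim \| (u_0,u_1) \|_{\cH^0}^2.
\end{equation}
\end{theorem}
\begin{proof}
For \eqref{2.3} see \cite{Str77} and \cite{LS95}. When $a = 2$, \eqref{2.4} consists of Hardy's inequality and the generalized Morawetz estimate, and when $a = \infty$ it is the trace lemma for the sphere. The other cases follow by interpolation, see \cite{FW11}. Estimate \eqref{2.5} follows from Plancherel's theorem in $t$ and the bound $\int_{|x| \leq R} |\widehat{\varphi d\omega}|^2 dx \lesssim R \| \varphi \|_{L^2(\Sp)}^2$ of \cite{AH76}.
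\end{proof}

Define the scale invariant norms
\begin{equation}\label{2.6}
\| u \|_{Y_a(I)}^a = \int_I \int_0^{\infty} \int_{\Sp} |r^{\frac{2}{p-1}} u|^a \, \frac{d\omega dr dt}{r^2}.
\end{equation}
The two norms in \eqref{1.7} are those of $Y_{p+1}$ and $Y_{(d+1)(p-1)/2}$. In case (C) both spaces equal $L_{t,x}^q$. Let $a_0 = p+1$ if $s \leq \frac12$ and $a_0 = 2p$ if $s > \frac12$, and set
\[
Y = Y_{a_0}, \qquad \| G \|_Z = \| r^2 G \|_{Y_{a_0/p}}.
\]
If $u_{tt} - \Delta u = G$, then
\begin{equation}\label{2.7}
\| u \|_{Y \cap Y_{p+1}} + \| (u,u_t) \|_{C_t \cH^s} \lesssim \| (u_0,u_1) \|_{\cH^s} + \| G \|_Z,
\end{equation}
and for $s \geq \frac12$ the $Y_{(d+1)(p-1)/2}$ norm may be added on the left. In case (C) this is \eqref{2.3}. In case (R), use \eqref{2.4} with $\sigma = s$, the dual of \eqref{2.4} with $\sigma = 1 - s$ and $a = (a_0/p)'$, and the Christ--Kiselev lemma \cite{CK01}. The lemma applies because $a_0/p \leq 2$, while all time exponents on the left exceed $2$. By H\"older's inequality,
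\begin{equation}\label{2.8}
\| F(u) - F(v) \|_Z \lesssim (\| u \|_Y + \| v \|_Y)^{p-1} \| u - v \|_Y.
\end{equation}

Estimates \eqref{2.7} and \eqref{2.8} give local existence and uniqueness by contraction. For small data they give a global solution with
\begin{equation}\label{2.9}
\| u \|_{Y \cap Y_{p+1}} \lesssim \| (u_0,u_1) \|_{\cH^s}.
\end{equation}
A global solution in $Y(\R)$ has $F(u) \in Z(\R)$. It therefore scatters, and the left side of \eqref{2.7} is $\lesssim \| (u_0,u_1) \|_{\cH^s} + \| u \|_Y^p$.

Call the data \emph{regular} if $\hat{u}_0, \hat{u}_1 \in C_0^{\infty}(\R^d \setminus \{0\})$ and only finitely many spherical harmonics occur. Since $\Omega$ commutes with the Fourier transform, regular data are dense for the norm $\| (\Omega u_0, \Omega u_1) \|_{\cH^s}$.

\begin{lemma}\label{l1}
For regular data there is a global finite energy solution $u$ of \eqref{1.4}, with $(u,u_t) \in C_t(H^1 \times L^2)$, which is radial if the data are. On bounded time intervals,
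\begin{equation}\label{2.10}
|u|^{p-1} \in L_{t,x}^{\frac{d+1}{2}}, \qquad u, \nabla_{t,x} u \in L_{t,x}^q, \qquad F(u) \in L_{t,x}^{q'}, \qquad u \in L_t^{\infty} H^{3/2}.
\end{equation}
\end{lemma}
\begin{proof}
The power $p$ is energy-subcritical. By \cite{GV85}, \cite{GV89} there is a unique global solution with $(u,u_t) \in C_t(H^1 \times L^2)$, and on bounded intervals it lies in $L_{t,x}^a$ for $2 \leq a < \frac{2(d+1)}{d-2}$. This range contains $q$, and it contains $\frac{(d+1)(p-1)}{2}$ because $0 < s < 1$. Since $\frac{1}{q'} = \frac1q + \frac{2}{d+1}$, we get $F(u) \in L_{t,x}^{q'}$.

Split the interval into finitely many pieces on which $|u|^{p-1}$ is small in $L_{t,x}^{(d+1)/2}$, and apply \eqref{2.3} to $u(t,x+z) - u(t,x)$ on each piece. The $L_{t,x}^q$ norm of this difference is then $O(|z|)$. Hence $\nabla u \in L_{t,x}^q$ and $\nabla F(u) \in L_{t,x}^{q'}$. Applying \eqref{2.3} to $\nabla u$ gives the rest of \eqref{2.10}.
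\end{proof}

\begin{lemma}\label{l2}
Suppose that the solutions in Lemma \ref{l1} obey $\| u \|_{Y(\R)} \leq M(A) < \infty$ whenever $\| (\Omega u_0, \Omega u_1) \|_{\cH^s} \leq A$. Then all data with $\| (\Omega u_0, \Omega u_1) \|_{\cH^s} \leq A$ give a global scattering solution. It is a limit in $Y(\R) \cap Y_{p+1}(\R)$ of solutions with regular data of norm at most $A$.
\end{lemma}
\begin{proof}
Approximate the data by regular data of norm at most $A$, with solutions $u_n$. By \eqref{2.7}, $(u_n, \partial_t u_n) \in C_t \cH^s$. For any $n$ and $k$, divide $\R$ into intervals on which both $u_n$ and $u_k$ are small in $Y$. The number of intervals depends only on $M(A)$. Using \eqref{2.7} and \eqref{2.8} on each interval shows that $u_n$ is a Cauchy sequence for the norm on the left of \eqref{2.7}. By \eqref{2.8}, the limit is a solution in $Y(\R)$.
\end{proof}

In view of Lemma \ref{l2} and \eqref{2.9}, we assume from now on that the data are regular and that
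\begin{equation}\label{2.11}
\| (\Omega u_0, \Omega u_1) \|_{\cH^s} \leq A, \qquad A \geq 1.
\end{equation}
We may replace $\Omega$ by $\Omega^{\gamma}$ in \eqref{2.11}, since either $\gamma = 1$ or $\Omega = 1$. By time reversal it is enough to estimate $u$ for $t \geq 0$.

\section{The weighted energy}
Let
\[
L = \partial_t + \partial_r, \qquad \Lb = \partial_t - \partial_r, \qquad Q = -\Delta_{\omega} + c_d, \qquad c_d = \frac{(d-1)(d-3)}{4} \geq 0.
\]
Let $h(t,r,\omega)$ be a smooth real function that vanishes for $r \leq r_0$, for some $r_0 > 0$. It will be chosen in the next section. Write
\begin{equation}\label{3.1}
r^{\frac{d-1}{2}} u = \psi + h.
\end{equation}
Then
\begin{equation}\label{3.2}
\Lb L \psi + r^{-2} Q \psi + r^{-\beta} F(\psi) = f,
\end{equation}
where
\begin{equation}\label{3.3}
f = -\Lb L h - r^{-2} Q h - r^{-\beta} \big( F(\psi + h) - F(\psi) \big).
\end{equation}
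Define two functions of $(t,r)$ by
\begin{equation}\label{3.4}
\begin{aligned}
e &= r^{\gamma} \int_{\Sp} |L\psi|^2 d\omega, \\
W &= \int_{\Sp} r^{\gamma - 2} (|\nabla_{\omega} \psi|^2 + c_d \psi^2) + \frac{2}{p+1} r^{\gamma - \beta} |\psi|^{p+1} \, d\omega.
\end{aligned}
\end{equation}
By \eqref{2.2}, $r^{\gamma - \beta} |\psi|^{p+1} = r^{-1} |r^{\kappa} \psi|^{p+1}$. Let $\Gamma_T = \{ t \geq 0, \ t + r \leq T \}$ and
\begin{equation}\label{3.5}
\mathcal{E}_0 = \int_0^{\infty} (e + W)(0,r) dr, \qquad \mathcal{E}(T) = \mathcal{E}_0 + \int_{\Gamma_T} r^{\gamma + 1} f^2 \, d\omega dr dt.
\end{equation}
The function $f$ vanishes for $r \leq r_0$ and is bounded on $\Gamma_T$ by a multiple of $1 + |u|^{p-1}$. Since $\frac{d+1}{2} \geq 2$, \eqref{2.10} shows that $\mathcal{E}(T)$ is finite and continuous in $T$ as soon as $\mathcal{E}_0 < \infty$.

\begin{lemma}\label{l3}
For every $T > 0$,
\begin{equation}\label{3.6}
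\int_{\Gamma_T} |r^{\kappa} \psi|^{p+1} \frac{d\omega dr dt}{r^2} \lesssim \mathcal{E}(T).
\end{equation}
Moreover, for almost every $y \in (0,T)$ and almost every $z \in \R$,
\begin{gather}
\int_0^y \int_{\Sp} |r^{\kappa} \psi(y - r, r, \omega)|^{p+1} \frac{d\omega dr}{r} \lesssim \mathcal{E}(T), \label{3.7} \\
\int_{\{ r : (z + r, r) \in \Gamma_T \}} e(z + r, r) dr \lesssim \mathcal{E}(T). \label{3.8}
\end{gather}
The constants do not depend on $h$.
\end{lemma}
\begin{proof}
The computation is that of \cite{DR10} and \cite{Yan19}, with a source term. Multiply \eqref{3.2} by $2 r^{\gamma} L\psi$ and integrate over the sphere. This gives
\begin{equation}\label{3.9}
\begin{aligned}
\Lb e + L W + \frac{\gamma}{r} e &+ (2 - \gamma) r^{\gamma - 3} \int (|\nabla_{\omega} \psi|^2 + c_d \psi^2) d\omega \\
&+ \frac{2(\beta - \gamma)}{p+1} r^{\gamma - \beta - 1} \int |\psi|^{p+1} d\omega = 2 r^{\gamma} \int f L\psi \, d\omega.
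\end{aligned}
\end{equation}
The identity holds in distributions on $r > 0$. Indeed, by \eqref{2.10}, $v = r^{-\frac{d-1}{2}} \psi$ has $\nabla_{t,x} v \in L_{loc}^q$ and $v_{tt} - \Delta v, F(v) \in L_{loc}^{q'}$. So the linear part of the identity follows by mollifying $v$, and the nonlinear part by the chain rule. By \eqref{2.2} and the Cauchy--Schwarz inequality, there are $c, C > 0$ with
\begin{equation}\label{3.10}
\Lb e + L W + \frac{c}{r} (e + W) \leq C r^{\gamma + 1} \int f^2 d\omega.
\end{equation}

Let $\chi$, $\chi_1$, $\chi_2$ be smooth functions with values in $[0,1]$. Take $\chi$ nondecreasing, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Take $\chi_1$, $\chi_2$ nonincreasing, with $\chi_1 = 0$ on $[T,\infty)$. Integrate \eqref{3.10} over $t \geq 0$ against $\chi(r/\epsilon) \chi_1(t+r) \chi_2(t-r)$. The boundary term at $t = 0$ is at most $\mathcal{E}_0$. When $\Lb$ is moved from $e$ onto $\chi(r/\epsilon)$, it produces a nonnegative term on the left, which we discard. Therefore
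\begin{equation}\label{3.11}
\begin{aligned}
\iint_{t \geq 0} \chi \Big[ \frac{c}{r} (e + W) \chi_1 \chi_2 &+ 2 W |\chi_1'| \chi_2 + 2 e \chi_1 |\chi_2'| \Big] dr dt \\
&\lesssim \mathcal{E}(T) + \frac{1}{\epsilon} \int_0^T \int_{\epsilon}^{2\epsilon} W dr dt.
\end{aligned}
\end{equation}
For $2\epsilon < r_0$, the last term is
\[
\lesssim \epsilon^{\gamma} \int_0^T \int_{\R^d} \frac{1}{|x|} \Big( |\nabla u|^2 + c_d \frac{u^2}{|x|^2} + |u|^{p+1} \Big) dx dt.
\]
This integral is finite by the Hardy and Hardy--Sobolev inequalities, because $u \in L_t^{\infty} H^{3/2}$, $c_3 = 0$, and $\frac d2 - \frac{d-1}{p+1} < \frac32$. Hence we may let $\epsilon \to 0$ in \eqref{3.11}.

Letting $\chi_1$ increase to $1_{(-\infty,T)}$ with $\chi_2 = 1$ proves \eqref{3.6}. Letting $-\chi_1'$ concentrate at $y$, or $-\chi_2'$ at $z$, proves \eqref{3.7} and \eqref{3.8} by the Lebesgue differentiation theorem.
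\end{proof}

\section{The incoming wave}
Let $w$ be the free wave with data $(u_0,u_1)$ and let $\phi = r^{\frac{d-1}{2}} w$, so that
\begin{equation}\label{4.1}
\Lb L \phi + r^{-2} Q \phi = 0.
\end{equation}
We first show that the incoming radiation field accounts for $L\phi$ at $t = 0$, up to an error of bounded weighted energy.

\begin{lemma}\label{l4}
There is a real function $g(y,\omega)$ on $\R \times \Sp$, containing finitely many spherical harmonics, whose Fourier transform in $y$ lies in $C_0^{\infty}(\R \setminus \{0\})$, such that
\begin{gather}
\| \Omega^{\gamma} g \|_{\dot{H}^s(\R; L_{\omega}^2)} \lesssim A, \label{4.2} \\
\int_0^{\infty} \int_{\Sp} r^{\gamma} |L\phi(0,r,\omega) - 2 \partial_y g(r,\omega)|^2 d\omega dr \lesssim A^2. \label{4.3}
\end{gather}
In case (R), $g$ does not depend on $\omega$.
\end{lemma}
\begin{proof}
Write $w = \operatorname{Re} \int e^{i(x \cdot \xi + t|\xi|)} \alpha(\xi) d\xi$, where $\alpha = (2\pi)^{-d} (\hat{u}_0 - i |\xi|^{-1} \hat{u}_1)$. Put $t = y - r$ and $\xi = \lambda \theta$, and apply stationary phase in $\theta \in \Sp$ as $r \to \infty$. The critical point $\theta = -\omega$ carries the factor $e^{i\lambda(y - 2r)}$, so its contribution to $\phi$ tends to zero after integration in $\lambda$. The critical point $\theta = \omega$ gives, with a complex constant $c$ depending on $d$,
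\[
\phi(y - r, r, \omega) \to g(y,\omega) := \operatorname{Re} \, c \int_0^{\infty} e^{i\lambda y} \lambda^{\frac{d-1}{2}} \alpha(\lambda \omega) d\lambda.
\]
The same argument with the amplitude $i\lambda(1 + \omega \cdot \theta) \alpha$ gives $L\phi(y - r, r, \omega) \to 2 \partial_y g(y,\omega)$. The map from the data to $g$ is linear and commutes with $\Omega$. By Plancherel's theorem, $\| g \|_{\dot{H}^{\sigma}(\R; L_{\omega}^2)} \lesssim \| (u_0,u_1) \|_{\cH^{\sigma}}$ for every $\sigma$. This proves \eqref{4.2}.

For $y > 0$ let $\delta(y,\omega) = L\phi(0,y,\omega) - 2\partial_y g(y,\omega)$. By the last estimate and Hardy's inequality,
\begin{equation}\label{4.4}
\| \delta \|_{L^2((0,\infty) \times \Sp)} \lesssim \| (u_0,u_1) \|_{\cH^1}.
\end{equation}
On the other hand, integrating \eqref{4.1} along the ray $t + r = y$ gives
\[
\delta(y,\omega) = -\int_y^{\infty} Q\phi(y - r, r, \omega) \frac{dr}{r^2}.
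\]
Use Minkowski's inequality, then the Cauchy--Schwarz inequality on each dyadic interval of $r$, and then \eqref{2.5} for the free wave $Qw$. For every $R > 0$ we obtain
\begin{equation}\label{4.5}
\| \delta \|_{L^2([R,2R] \times \Sp)} \leq \int_R^{\infty} \| Q\phi(\cdot, r, \cdot) \|_{L_{t,\omega}^2} \frac{dr}{r^2} \lesssim \frac1R \| (\Omega^2 u_0, \Omega^2 u_1) \|_{\cH^0}.
\end{equation}

Decompose the data into pieces with dyadic frequency $N$ on which $\Omega$ equals an eigenvalue $\ell$. Let $A_{N,\ell}$ be the $\cH^s$ norm of such a piece and $\delta_{N,\ell}$ its contribution to $\delta$. By \eqref{4.4} and \eqref{4.5},
\[
R^{1-s} \| \delta_{N,\ell} \|_{L^2([R,2R] \times \Sp)} \lesssim \min \Big\{ \Big( \frac{RN}{\ell^2} \Big)^{1-s}, \Big( \frac{RN}{\ell^2} \Big)^{-s} \Big\} \, \ell^{\gamma} A_{N,\ell}.
\]
Since $0 < s < 1$, Schur's test applies in the dyadic parameters $R$ and $N$, uniformly in $\ell$. Different values of $\ell$ are orthogonal on each sphere. So the left side of \eqref{4.3} is $\lesssim \sum_{N,\ell} \ell^{2\gamma} A_{N,\ell}^2 \lesssim A^2$.
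\end{proof}

Fix a parameter $\Lambda \geq 1$. For each $r > 0$ consider the self-adjoint operator
\begin{equation}\label{4.6}
\rho = \frac{r D_y}{\Lambda \Omega^2}, \qquad D_y = -i \partial_y,
\end{equation}
on $L^2(\R \times \Sp)$. A function $n(\rho)$ multiplies the component with frequency $\tau$ in $y$ and with $\Omega = \ell$ by $n(r\tau / \Lambda \ell^2)$. Thus $n(\rho) g$ is a function of $(y,r,\omega)$. No implicit constant below depends on $\Lambda$.

\begin{lemma}\label{l5}
Let $2 \leq a < \infty$, $2 \leq b \leq \infty$, and $\nu = \frac1a - \kappa$. Suppose that $n \in C^{\infty}(\R)$ and
\begin{equation}\label{4.7}
\int_{\R} \big( |n(\zeta)|^2 + |\zeta n'(\zeta)|^2 \big) |\zeta|^{-2\nu - 1} d\zeta < \infty.
\end{equation}
Then
\begin{equation}\label{4.8}
\big\| r^{-\nu} \Omega^{1 + \frac2a} n(\rho) g \big\|_{L_y^a L^b(\frac{dr}{r}) L_{\omega}^2} \lesssim_n \Lambda^{-\nu} A.
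\end{equation}
\end{lemma}
\begin{proof}
Let $X$ be the Hilbert space of $L_{\omega}^2$ valued functions of $r$ that belong to $H^1(\R)$ in the variable $\log r$. Then $X \subset L^b(\frac{dr}{r}) L_{\omega}^2$. By the Sobolev embedding for Hilbert space valued functions, $\dot{H}^{\frac12 - \frac1a}(\R; X) \subset L^a(\R; X)$. A change of variables and \eqref{4.7} give
\[
\Big\| r^{-\nu} n\Big( \frac{r\tau}{\Lambda \ell^2} \Big) \Big\|_{H^1(d \log r)} \lesssim \Big( \frac{|\tau|}{\Lambda \ell^2} \Big)^{\nu}.
\]
By Plancherel's theorem in $y$ and orthogonality in $\ell$, the left side of \eqref{4.8} is therefore
\[
\lesssim \Lambda^{-\nu} \big\| \Omega^{1 + \frac2a - 2\nu} g \big\|_{\dot{H}^{\frac12 - \frac1a + \nu}(\R; L_{\omega}^2)}.
\]
Here $1 + \frac2a - 2\nu = \gamma$ and $\frac12 - \frac1a + \nu = s$, so \eqref{4.2} applies.
\end{proof}

Let $m$ be a smooth, even, real function with $m = 0$ on $[-1,1]$ and $m = 1$ outside $[-2,2]$. We choose
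\begin{equation}\label{4.9}
h = m(\rho) g, \qquad \text{evaluated at } y = t + r.
\end{equation}
This function is real and smooth. It vanishes for small $r$ because $g$ has bounded frequencies, so Section 3 applies. Define $b_0$ by
\begin{equation}\label{4.10}
b_0 = \frac{2(p+1)}{3-p} \quad \text{if } p < 3, \qquad b_0 = \infty \quad \text{if } p \geq 3.
\end{equation}

\begin{proposition}\label{p2}
For the function $h$ in \eqref{4.9},
\begin{gather}
\int r^{\gamma + 1} |\Lb L h + r^{-2} Q h|^2 \, d\omega dr dt \lesssim \Lambda^{\gamma} A^2, \label{4.11} \\
\int |r^{\kappa} h|^a \frac{d\omega dr dt}{r^2} \lesssim \Lambda^{a\kappa - 1} A^a \qquad \text{for } a \in \{ p+1, 2p \}, \label{4.12} \\
\int_{\R} \| r^{-s} h(y - r, r, \omega) \|_{L^{b_0}(\frac{d\omega dr}{r})}^2 \, dy \lesssim \Lambda^{-2s} A^2, \label{4.13} \\
\mathcal{E}_0 \lesssim \Lambda^{\gamma} A^2 + A^{p+1}. \label{4.14}
\end{gather}
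\end{proposition}
\begin{proof}
We use the following embeddings on the sphere:
\begin{equation}\label{4.15}
H_{\omega}^1 \subset L_{\omega}^{p+1}, \qquad H_{\omega}^{1 + \frac1p} \subset L_{\omega}^{2p}, \qquad H_{\omega}^2 \subset L_{\omega}^{b_0}.
\end{equation}
In case (R) they are needed only for constants. In case (C), the Sobolev exponents $(d-1)(\frac12 - \frac1a)$ for $a = p+1$, $2p$, $b_0$ are
\[
\frac{2}{p+1} < 1, \qquad \frac2p < 1 + \frac1p, \qquad \frac{4}{p+1} < 2,
\]
so \eqref{4.15} holds.

The function $m$ satisfies \eqref{4.7} whenever $\nu > 0$, which by \eqref{2.2} is true for $2 \leq a \leq 2p$. Note that $\nu = s$ when $a = 2$. By \eqref{4.15}, Lemma \ref{l5} with $b = a$ gives \eqref{4.12}, and Lemma \ref{l5} with $a = 2$, $b = b_0$ gives \eqref{4.13}.

In the coordinates $(y,r)$ we have $L = 2\partial_y + \partial_r$, $\Lb = -\partial_r$ and $r \partial_y = i \Lambda \Omega^2 \rho$. Hence
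\begin{align}
r^2 \Lb L h &= -2i \Lambda \Omega^2 \rho^2 m'(\rho) g - \rho^2 m''(\rho) g, \label{4.16} \\
r (2 \partial_y g - L h) &= 2i \Lambda \Omega^2 \rho (1 - m(\rho)) g - \rho m'(\rho) g. \label{4.17}
\end{align}
All four functions of $\rho$ here satisfy \eqref{4.7} with $\nu = s$. For $\rho(1 - m(\rho))$ this uses $s < 1$. Since $r^{\gamma + 1} r^{-4} = r^{-2s - 1}$, Lemma \ref{l5} with $a = b = 2$, applied to \eqref{4.16} and to $Qh$, bounds the left side of \eqref{4.11} by $(\Lambda \cdot \Lambda^{-s} A)^2 = \Lambda^{\gamma} A^2$.

It remains to prove \eqref{4.14}. At $t = 0$ we have $\psi = \phi - h$ and $L\psi = L\phi - Lh$. The initial surface is the diagonal $y = r$, and every continuous $H(y,r,\omega)$ obeys
\begin{equation}\label{4.18}
\int_0^{\infty} \| H(r,r,\cdot) \|_{L_{\omega}^2}^a dr \leq \| H \|_{L_y^a L_r^{\infty} L_{\omega}^2}^a.
\end{equation}
Since $r^{\gamma} r^{-2} = r^{-2s}$, \eqref{4.17}, \eqref{4.18} and Lemma \ref{l5} with $a = 2$, $b = \infty$ give
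\[
\int_{t = 0} r^{\gamma} |2\partial_y g - Lh|^2 d\omega dr \lesssim \Lambda^{\gamma} A^2.
\]
Together with \eqref{4.3}, this shows $\int e(0,r) dr \lesssim \Lambda^{\gamma} A^2$. Next, \eqref{4.15}, \eqref{4.18} and Lemma \ref{l5} with $b = \infty$ and $a = 2$, $p+1$ give
\[
\int_{t = 0} r^{-2s} |\Omega h|^2 + r^{-1} |r^{\kappa} h|^{p+1} \, d\omega dr \lesssim A^2 + A^{p+1}.
\]
The same bound holds with $\phi$ in place of $h$. To see this, note that $r^{\kappa} \phi(0) = r^{\frac d2 - s} u_0$, apply \eqref{2.4} to $\Omega u_0$ with $\sigma = s$ and $a = 2$, $p+1$, and use \eqref{4.15}. Therefore $\int W(0,r) dr \lesssim A^2 + A^{p+1}$, and \eqref{4.14} follows.
\end{proof}

\section{Proof of Theorem \ref{t1}}
\begin{proof}[Proof of Theorem \ref{t1}]
The argument up to \eqref{5.4} is valid in both cases (C) and (R). We have $|F(\psi + h) - F(\psi)| \lesssim |\psi|^{p-1} |h| + |h|^p$, and $\gamma + 1 - 2\beta = 2p\kappa - 2$ by \eqref{2.1}. Hence
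\[
r^{\gamma + 1 - 2\beta} |F(\psi + h) - F(\psi)|^2 \lesssim \frac1r |r^{\kappa} \psi|^{2(p-1)} |r^{-s} h|^2 + \frac{1}{r^2} |r^{\kappa} h|^{2p}.
\]
Set
\begin{equation}\label{5.1}
B = A^{p+1} + \Lambda^{\gamma} A^2 + \Lambda^{2p\kappa - 1} A^{2p}.
\end{equation}
By \eqref{3.3}, \eqref{3.5} and Proposition \ref{p2},
\begin{equation}\label{5.2}
\mathcal{E}(T) \lesssim B + \int_0^T \int_0^y \int_{\Sp} |r^{\kappa} \psi|^{2(p-1)} |r^{-s} h|^2 \, \frac{d\omega dr}{r} \, dy,
\end{equation}
where the integrand is evaluated at $t = y - r$. Also, since $r^{\frac{2}{p-1}} u = r^{\kappa}(\psi + h)$, \eqref{3.6} and \eqref{4.12} give
\begin{equation}\label{5.3}
\| u \|_{Y_{p+1}([0,\infty))}^{p+1} \lesssim \sup_T \mathcal{E}(T) + A^{p+1}.
\end{equation}

Suppose $p \leq 3$, which always holds in case (C). Then $\frac{2(p-1)}{p+1} + \frac{2}{b_0} = 1$. Apply H\"older's inequality on each cone $t + r = y$ in \eqref{5.2}. The factor containing $\psi$ is bounded for almost every $y$ by \eqref{3.7}, and the factor containing $h$ is integrated in $y$ by \eqref{4.13}. Thus, for a constant $C_1 \geq 1$ independent of $\Lambda$ and $T$,
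\begin{equation}\label{5.4}
\mathcal{E}(T) \leq C_1 B + C_1 \Lambda^{-2s} A^2 \mathcal{E}(T)^{\frac{2(p-1)}{p+1}}.
\end{equation}

Now let $s = \frac12$ and choose $\Lambda = 2 C_1 A^{p-1}$. Then
\[
B = A^{p+1} + \Lambda A^2 + \Lambda^{-1} A^{2p} \lesssim A^{p+1}.
\]
The last term in \eqref{5.4} equals
\[
\frac12 \big( A^{p+1} \big)^{\frac{3-p}{p+1}} \mathcal{E}(T)^{\frac{2(p-1)}{p+1}} \leq \frac12 A^{p+1} + \frac12 \mathcal{E}(T),
\]
because the two exponents are nonnegative and add up to one. Since $\mathcal{E}(T)$ is finite, we conclude that $\mathcal{E}(T) \lesssim A^{p+1}$ for all $T$. By \eqref{5.3} and time reversal, $\| u \|_{L_{t,x}^q(\R \times \R^d)} \lesssim A$ for regular data satisfying \eqref{2.11}.

Lemma \ref{l2} now gives global existence and scattering for all data satisfying \eqref{1.2}, with $\| u \|_{L_{t,x}^q} \lesssim \max(A,1)$. Combined with \eqref{2.9} for small data, this proves \eqref{1.3}. The bound in $\cH^{1/2}$ follows from \eqref{2.7} and \eqref{2.8}.
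\end{proof}

\section{Proof of Theorem \ref{t2}}
Throughout this section we are in case (R). Above the conformal power, the flux through outgoing cones gives a pointwise bound.

\begin{lemma}\label{l6}
If $s > \frac12$, then $|r^{\kappa} \psi| \lesssim A + \mathcal{E}(T)^{1/2}$ on $\Gamma_T$.
\end{lemma}
\begin{proof}
Here $\kappa < 0$ and $\gamma < 1$. By \eqref{2.4} with $a = \infty$, $|r^{\kappa} \phi(0,r)| \lesssim A$. By \eqref{4.2} and the Cauchy--Schwarz inequality,
\[
|r^{\kappa} h| \lesssim r^{\kappa} \int_{|\tau| \geq \Lambda / r} |\hat{g}(\tau)| d\tau \lesssim \Lambda^{\kappa} A \leq A.
\]
So $|\psi(0,r)| \lesssim A r^{-\kappa}$. Since $u$ is radial and belongs to $C_t H^1$, $\psi$ is continuous and vanishes at $r = 0$.

Follow the outgoing ray through $(t,r) \in \Gamma_T$ backward until it meets $r = 0$ or $t = 0$. The ray stays in $\Gamma_T$, and at its starting point $|\psi| \lesssim A r^{-\kappa}$, because $r^{-\kappa}$ is increasing. For almost every ray, \eqref{3.8} shows that the change in $\psi$ along it is
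\[
\lesssim \mathcal{E}(T)^{1/2} \Big( \int_0^r \lambda^{-\gamma} d\lambda \Big)^{1/2} \lesssim \mathcal{E}(T)^{1/2} r^{-\kappa}.
\]
The lemma follows by continuity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
Put $D(T) = B + \mathcal{E}(T)$, and let
\[
\theta = \frac{2(p-1)}{p+1} \quad \text{if } p \leq 3, \qquad \theta = \frac{p-1}{2} \quad \text{if } p > 3.
\]
We claim that, for some $C_2$ independent of $\Lambda$ and $T$,
\begin{equation}\label{6.1}
D(0) \leq C_2 B, \qquad D(T) \leq C_2 B + C_2 \Lambda^{-2s} A^2 D(T)^{\theta}.
\end{equation}
The first bound follows from \eqref{4.14}. For $p \leq 3$ the second follows from \eqref{5.4}. If $p > 3$, then $d = 3$ and $s > \frac12$. In that case Lemma \ref{l6} gives $|r^{\kappa} \psi|^{2(p-1)} \lesssim D(T)^{\frac{p-3}{2}} |r^{\kappa} \psi|^{p+1}$, and we use \eqref{3.7} and \eqref{4.13} in \eqref{5.2}.

Since $D$ is continuous, \eqref{6.1} implies $D(T) \leq 2 C_2 B$ for all $T$, provided that
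\begin{equation}\label{6.2}
\Lambda^{-2s} A^2 B^{\theta - 1} \leq \frac12 (2C_2)^{-\theta}.
\end{equation}
We arrange \eqref{6.2} using a large constant $K = K(d,p)$.

If $s < \frac12$, then $\theta < 1$ and $B \geq 1$, so $\Lambda = K A^{1/s}$ works. With this choice $B$ is bounded by a constant times a power of $A$.

If $s \geq \frac12$, take $\Lambda^{\gamma} = K A^{p-1}$. Since $\gamma \leq 1$ and $\kappa \leq 0$, we have $K A^{p+1} \leq B \leq 3K A^{p+1}$. With $\mu = \frac{s}{1-s} \geq 1$, the left side of \eqref{6.2} is comparable to
\[
K^{\theta - 1 - \mu} A^{\eta}, \qquad \eta = 2 - \mu(p-1) + (p+1)(\theta - 1).
\]
The power of $K$ is negative because $p < 5$ gives $\theta < 2$. For $p \leq 3$, $\eta = (1 - \mu)(p-1) \leq 0$. For $p > 3$ we have $d = 3$ and $\mu = \frac{3p-7}{5-p} \geq 1 + 2(p-3)$, so $\eta \leq -\frac32 (p-1)(p-3) < 0$. Hence \eqref{6.2} holds for $K$ large, and $B \lesssim A^{p+1}$.

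In all cases \eqref{5.3} and time reversal give $\| u \|_{Y_{p+1}(\R)}^{p+1} \lesssim B$. When $s > \frac12$, Lemma \ref{l6}, \eqref{3.6} and \eqref{4.12} also give $\| u \|_{Y_{2p}(\R)}^{2p} \lesssim B^{\frac{p+1}{2}}$. So for regular data satisfying \eqref{2.11}, $\| u \|_{Y(\R)}$ is bounded polynomially in $A$, and $\| u \|_{Y_{p+1}(\R)} \lesssim A$ if $s \geq \frac12$. Lemma \ref{l2} and \eqref{2.9} extend these bounds to all radial data in $\cH^s$ and give scattering. The remaining bounds in \eqref{1.6} and \eqref{1.7} follow from \eqref{2.7} and \eqref{2.8}.
\end{proof}

\begin{thebibliography}{DLMM18}

\bibitem[AH76]{AH76}
S.~Agmon and L.~H\"ormander.
\newblock Asymptotic properties of solutions of differential equations with simple characteristics.
\newblock {\em J. Analyse Math.}, 30:1--38, 1976.

\bibitem[Bou98]{Bou98}
J.~Bourgain.
\newblock Refinements of Strichartz' inequality and applications to 2D-NLS with critical nonlinearity.
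\newblock {\em Int. Math. Res. Not.}, 1998(5):253--283, 1998.

\bibitem[CK01]{CK01}
M.~Christ and A.~Kiselev.
\newblock Maximal functions associated to filtrations.
\newblock {\em J. Funct. Anal.}, 179:409--425, 2001.

\bibitem[DR10]{DR10}
M.~Dafermos and I.~Rodnianski.
\newblock A new physical-space approach to decay for the wave equation with applications to black hole spacetimes.
\newblock In {\em XVIth International Congress on Mathematical Physics}, pages 421--432. World Scientific, 2010.

\bibitem[Dod16]{Dod16}
B.~Dodson.
\newblock Global well-posedness and scattering for the radial, defocusing, cubic wave equation with initial data in a critical Besov space.
\newblock arXiv:1608.02020.

\bibitem[Dod18a]{Dod18a}
B.~Dodson.
\newblock Global well-posedness and scattering for the radial, defocusing, cubic nonlinear wave equation.
\newblock arXiv:1809.08284.

\bibitem[Dod18b]{Dod18b}
B.~Dodson.
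\newblock Global well-posedness for the radial, defocusing, nonlinear wave equation for $3<p<5$.
\newblock arXiv:1810.02879.

\bibitem[Dod21]{Dod21}
B.~Dodson.
\newblock Global well-posedness of the energy subcritical nonlinear wave equation with initial data in a critical space.
\newblock arXiv:2108.03224.

\bibitem[Dod22]{Dod22}
B.~Dodson.
\newblock Global well-posedness of the radial conformal nonlinear wave equation with initial data in a critical space.
\newblock arXiv:2206.13586.

\bibitem[Dod23a]{Dod23a}
B.~Dodson.
\newblock Sharp global well-posedness and scattering for the radial conformal nonlinear wave equation.
\newblock arXiv:2305.15633.

\bibitem[Dod23b]{Dod23b}
B.~Dodson.
\newblock Sharp global well-posedness and scattering for the radial nonlinear intercritical wave equation.
\newblock arXiv:2311.06309.

\bibitem[DLMM18]{DLMM18}
B.~Dodson, A.~Lawrie, D.~Mendelson, and J.~Murphy.
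\newblock Scattering for defocusing energy subcritical nonlinear wave equations.
\newblock arXiv:1810.03182.

\bibitem[FW11]{FW11}
D.~Fang and C.~Wang.
\newblock Weighted Strichartz estimates with angular regularity and their applications.
\newblock {\em Forum Math.}, 23:181--205, 2011.

\bibitem[Fri62]{Fri62}
F.~G. Friedlander.
\newblock On the radiation field of pulse solutions of the wave equation.
\newblock {\em Proc. Roy. Soc. London Ser. A}, 269:53--65, 1962.

\bibitem[GV85]{GV85}
J.~Ginibre and G.~Velo.
\newblock The global Cauchy problem for the non linear Klein--Gordon equation.
\newblock {\em Math. Z.}, 189:487--505, 1985.

\bibitem[GV89]{GV89}
J.~Ginibre and G.~Velo.
\newblock The global Cauchy problem for the non linear Klein--Gordon equation II.
\newblock {\em Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 6:15--35, 1989.

\bibitem[KPV00]{KPV00}
C.~Kenig, G.~Ponce, and L.~Vega.
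\newblock Global well-posedness for semi-linear wave equations.
\newblock {\em Comm. Partial Differential Equations}, 25:1741--1752, 2000.

\bibitem[LS95]{LS95}
H.~Lindblad and C.~D. Sogge.
\newblock On existence and scattering with minimal regularity for semilinear wave equations.
\newblock {\em J. Funct. Anal.}, 130:357--426, 1995.

\bibitem[MYZ20]{MYZ20}
C.~Miao, J.~Yang, and T.~Zhao.
\newblock The global well-posedness and scattering for the 5-dimensional defocusing conformal invariant NLW with radial initial data in a critical Besov space.
\newblock {\em Pacific J. Math.}, 305:251--290, 2020.

\bibitem[She18]{She18}
R.~Shen.
\newblock Energy distribution of radial solutions to energy subcritical wave equation with an application on scattering theory.
\newblock arXiv:1808.08656.

\bibitem[Ste05]{Ste05}
J.~Sterbenz.
\newblock Angular regularity and Strichartz estimates for the wave equation. With an appendix by I.~Rodnianski.
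\newblock {\em Int. Math. Res. Not.}, 2005(4):187--231, 2005.

\bibitem[Str68]{Str68}
W.~A. Strauss.
\newblock Decay and asymptotics for $\Box u = F(u)$.
\newblock {\em J. Funct. Anal.}, 2:409--457, 1968.

\bibitem[Str77]{Str77}
R.~S. Strichartz.
\newblock Restrictions of Fourier transforms to quadratic surfaces and decay of solutions of wave equations.
\newblock {\em Duke Math. J.}, 44:705--714, 1977.

\bibitem[Yan19]{Yan19}
S.~Yang.
\newblock Global behaviors of defocusing semilinear wave equations.
\newblock arXiv:1908.00606.

\end{thebibliography}

\end{document}
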